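\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,esint}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\wk}{\rightharpoonup}

\begin{document}

\title{Calabi-Yau limits of metrics with holonomy G$_{\mathbf2}$}
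\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A metric with holonomy $G_2$ and a circle symmetry can be studied through its 6-dimensional quotient, as in the work of Atiyah and Witten \cite{AW} and of Apostolov and Salamon \cite{AS}. The quotient inherits an $SU(3)$ structure with torsion, together with a function recording the length of the orbits. In the K\"ahler case treated in \cite{AS}, this function determines the Ricci form. A compact manifold with holonomy $G_2$ has no Killing fields, and can acquire a 6-dimensional quotient only asymptotically, by collapsing in the sense of Gromov and Hausdorff. The duality between M-theory and type IIA strings suggests that the limit should be a Calabi-Yau 3-fold, or the quotient of one by an antiholomorphic involution \cite{KM}.

We prove that this is always so. If compact 7-manifolds with holonomy contained in $G_2$ converge to a compact space $N$ of essential dimension 6, then $N$ is smooth outside a closed set of codimension at least 3, and the smooth part has holonomy contained in $SU(3)\rtimes\Z_2$ (Theorem~\ref{thm2}). Nothing is assumed about curvature, topology, or the existence of a circle fibration, and the bound on the codimension is sharp. The result is deduced from a statement valid in every dimension. A compact limit of codimension one of manifolds with a parallel spinor has constant density, and away from such a singular set it is Ricci-flat, with a local parallel spinor of its own (Theorem~\ref{thm1}).

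The closest earlier result is that of Sun and Zhang \cite{SZ}, who showed that the 3-dimensional limits of hyperk\"ahler K3 surfaces are the flat orbifolds $\T^3/\Z_2$ realized by Foscolo \cite{Fo}; see also Lott \cite{Lo}. In dimension four, the Gauss-Bonnet formula and the regularity theorem of Cheeger and Tian \cite{CT} bound the curvature away from finitely many points. No such bound is available to us. In higher dimensions, Naber and Tian \cite{NT} obtained Ricci-flat limits under the assumption of bounded sectional curvature. Our theorem may also be viewed as a compact converse to the construction of Foscolo, Haskins and Nordstr\"om \cite{FHN}, which produces collapsed $G_2$ metrics from Calabi-Yau 3-folds. It has no analogue in codimension two, where limits need not be Ricci-flat \cite{GW}.

The guiding observation is Bochner's: the length $\ell$ of a Killing field on a Ricci-flat manifold is subharmonic. In our setting there is no Killing field, but $\ell$ survives as the density of the limit measure. It is initially only a measurable function, on a space that is not known to have any smooth points. In \S1 we derive from the parallel spinor two identities for harmonic maps to $\R^n$, which take the place of the quotient equations. One of them is used in \S2 to show that harmonic coordinates can degenerate only where the volume ratio tends to zero (Proposition~\ref{mass}). The other is combined in \S3 with the resolvent of the Dirac operator, and gives the subharmonicity of $\ell$ wherever the coordinates do not degenerate (Proposition~\ref{dirac}). These two estimates are the main new ingredients.

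It remains to show that the other points are negligible. The tool for this, described in \S4, is Perelman's entropy corrected by $\log\ell$. Such a correction, and a distributional identity for $\log\ell$, appear in recent work of Ren \cite{Re}, and an upper bound for the density of Ricci limits is obtained in \cite{SC}. We include proofs of the forms that we need. In \S5 we study tangent cones and conclude that, where $\ell$ is bounded below, the degenerate points are confined to codimension three. The final section completes the proofs and gives examples.

\section{Frames and spinors}

Let $n\ge3$. Fix a unit spinor $\psi_0$ for $Spin(n+1)$, with stabilizer $G$ and isotropy algebra $\fg$. As $-1\notin G$, we regard $G$ as a subgroup of $SO(n+1)$. A complete connected Riemannian $(n+1)$-manifold $Y$ with a torsion-free $G$ structure will be called \emph{admissible}. It is Ricci-flat and has a parallel unit spinor $\psi$. Only finitely many groups $G$ occur up to conjugacy, so any sequence of complete $(n+1)$-manifolds with parallel spinors has a subsequence that is admissible for a single $G$. The cases of most interest are $G_2$ with $n=6$, and $Spin(7)$ with $n=7$.

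We need two algebraic facts. First, $G$ acts freely on independent $k$-tuples of vectors when $k\ge n-2$. For the stabilizer of such a tuple lies in a copy of $Spin(3)=SU(2)$, which acts on spinors by a sum of standard representations. Second, let $\Omega$ be the 4-form with components $\ip{e_\al e_\beta e_\mu e_\nu\psi_0,\psi_0}$ for distinct indices. Then
\begin{equation}\label{Omega}
A_{\al\beta}=\tfrac12\Omega_{\al\beta\mu\nu}A_{\mu\nu}\qquad\hbox{for }A\in\fg.
\end{equation}
To see this, multiply $A_{\mu\nu}e_\mu e_\nu\psi_0=0$ by $e_\al e_\beta$ and take the inner product with $\psi_0$. Inner products of spinors are real throughout. Repeated indices are summed, Greek ones over $0,\dots,n$ and $a,b,c,\dots$ over $1,\dots,n$.

Let $\Phi=(\Phi_k)$ be a finite set of generators for the $G$-invariant polynomials in $n$ vectors $X=(X_1,\dots,X_n)$, chosen to include the entries $Q_{ab}=\ip{X_a,X_b}$ of the Gram matrix. The map $\Phi$ separates orbits. Every smooth invariant is a smooth function of $\Phi$ \cite{Sch}, so $\Phi$ embeds the manifold of orbits of independent tuples.

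Now let $u=(u^1,\dots,u^n)$ be harmonic on an open subset of an admissible manifold, and take $X_a=\na u^a$. Let $X_0$ be the cross product of $X_1,\dots,X_n$. All the $X_\al$ are divergence-free, and $X_0u=0$. We regard $\Phi=\Phi(X)$ as a function on $Y$. Since $\na^*\na X_a=0$, we have
\begin{equation}\label{Phi}
|\na\Phi|\le C|\na^2u|,\qquad|\Delta\Phi|\le C|\na^2u|^2,\qquad\Delta\tr Q=2|\na^2u|^2,
\end{equation}
where $C$ depends only on $G$ and a bound for $|\na u|$. On the set $\det Q>0$, put
\[e=X_0/|X_0|,\qquad H=-\na_ee.\]
Thus $H\perp e$ and $\ip{H,X_c}=\na^2u^c(e,e)=-(Q^{-1})_{ab}\na^2u^c(X_a,X_b)$. We also record the formula
\begin{equation}\label{christ}
2\na^2u^c(X_a,X_b)=X_aQ_{bc}+X_bQ_{ac}-X_cQ_{ab}.
\end{equation}

If the fibres of $u$ were the orbits of a circle action preserving $\psi$, then $H$ would be the logarithmic gradient of their length, and $X_0\Phi$ would vanish. The following identities keep track of the terms in $X_0\Phi$. The Dirac operator is denoted by $D$.

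\begin{lemma}\label{alg}
\textup{(i)} There are smooth equivariant spinor-valued functions $F_k$ of independent $n$-tuples such that, where $\det Q>0$,
\[D(e\cdot\psi)=-H\cdot e\cdot\psi+\textstyle\sum_k(X_0\Phi_k)F_k(X).\]
\textup{(ii)} For each orthonormal $n$-tuple $o$ there are linear functions $B_{ac}=-B_{ca}$ and $B_c$ of $\Phi-\Phi(o)$, with uniformly bounded coefficients, such that everywhere
\[\big|X_aQ_{ac}-\tfrac13X_c\tr Q-X_aB_{ac}-X_0B_c\big|\le C\,|\Phi-\Phi(o)|\,|\na^2u|.\]
\end{lemma}

\begin{proof} Work first at a point where $Q=I$, and express $\fg$ and $\Omega$ in the frame $(X_\al)$. Let $A_\al$ be the matrix with entries $A_{\al\beta\ga}=\ip{\na_{X_\al}X_\beta,X_\ga}$. Then
\[A_{\al b\ga}=A_{\ga b\al},\qquad A_{\al b\al}=0,\qquad A_{\al0b}=-A_{\al b0},\qquad A_{0b0}=H_b.\]
A linear function of $A_\al$ that vanishes on $\fg$ is a linear function of $X_\al\Phi$. Write $\equiv$ for equality modulo linear functions of $X_0\Phi$, so that we may calculate as though $A_0\in\fg$. In particular,
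\begin{equation}\label{vert}A_{a0b}=-A_{0ba}\equiv A_{0ab}.\end{equation}
Since $\fg$ annihilates $\psi$, we have $(A_{0ab}X_aX_b+2A_{00b}X_0X_b)\psi\equiv0$. Therefore
\[D(e\cdot\psi)=A_{\al0b}X_\al X_b\psi\equiv-A_{00b}X_0X_b\psi=-H\cdot e\cdot\psi.\]
Any point with $\det Q>0$ is reduced to this case by a constant linear change of $u$. So at such a point $D(e\cdot\psi)+H\cdot e\cdot\psi$ is a linear function of $(\na_{X_0}X_a)$, depending smoothly on $X$, that vanishes on the tangent space to the orbit of $X$. This proves (i).

For (ii), let $\hat A_\al$ be the skew part of $A_\al$, and set
\[P_{\al\beta\ga}=\hat A_{\al\beta\ga}-\tfrac12\Omega_{\beta\ga\mu\nu}A_{\al\mu\nu}.\]
By (\ref{Omega}), the skew matrix $P_\al$ equals $L(X_\al\Phi)$, for a linear map $L$ depending only on the orbit of $X$. Harmonicity gives $\hat A_{\al\al c}=\frac12X_aQ_{ac}$. In the sum $\Omega_{\al c\mu\nu}A_{\al\mu\nu}$ the terms with $\mu\ne0$ cancel, by the symmetry of the Hessian. Using (\ref{vert}) and (\ref{Omega}), the rest is
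\[\Omega_{ac0b}A_{a0b}\equiv\Omega_{c0ab}A_{0ab}\equiv2H_c.\]
Moreover, $H_c=\frac12X_c\tr Q-X_aQ_{ac}$ by (\ref{christ}). Hence
\[P_{aac}\equiv P_{\al\al c}\equiv\tfrac12X_aQ_{ac}-H_c=\tfrac32X_aQ_{ac}-\tfrac12X_c\tr Q.\]
We can thus choose $B_{ac},B_c$ so that the expression in (ii) vanishes whenever $X$ lies in the orbit of $o$. In general this expression is linear in $\na^2u$, with coefficients polynomial in $X$. The distance of $X$ from the orbit is at most $C|\Phi-\Phi(o)|$, and the estimate follows.\end{proof}

\section{Volume and harmonic coordinates}

Lemma~\ref{alg}(ii) is a linearized form of Witten's spinorial mass identity \cite{Wi}; compare Minerbe's use of harmonic coordinates on circle fibrations \cite{Mi}. We shall integrate it over many scales, renormalizing $u$ at each one in the manner of \cite{ChN,CJN}.

Say that a space is \emph{$\eps$-Euclidean at $(p,r)$} if $B_{r/\eps}(p)$ is within pointed Gromov-Hausdorff distance $\eps r$ of the corresponding ball in $\R^n$. A harmonic map $u\colon B_r(p)\to\R^k$ is \emph{$\eps$-splitting} if
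\[|\na u^a|\le1+\eps,\qquad\fint_{B_r(p)}\big(|Q-I|+r^2|\na^2u|^2\big)\le\eps.\]
Such maps exist whenever a much larger ball is close enough to a ball in a product with $\R^k$ \cite{CC,ChN}. For the reference measure $\m$, at present a multiple of the volume, set
\[\theta(p,r)=r^{-n}\m(B_r(p)),\qquad Q_r=Q_r(p)=\fint_{B_r(p)}Q.\]
We regard $u_r=r^{-1}Q_r^{-1/2}(u-u(p))$ as a map on $B_r(p)$ rescaled to unit radius, and let $\de(r)^2$ be the mean of $|\na^2u_r|^2$ over that ball.

\begin{prop}\label{mass} There exist $\ga\in(0,\frac18)$ and $C$ such that, for every $\eta>0$, the following holds when $\eps$ is sufficiently small. Let $Y$ be admissible and $\eps$-Euclidean at $(p,r)$ for all $r\in[s,1]$, and let $u\colon B_1(p)\to\R^n$ be $\eps$-splitting. Then
\begin{enumerate}
\item[(i)] $u_r$ is an $\eta$-Gromov-Hausdorff approximation to the Euclidean unit ball, for each $r\in[s,1]$;
\item[(ii)] $\theta(p,s)\le(1+\eta)(\det Q_s)^{1/7}\,\theta(p,1)$;
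\item[(iii)] $\sum_{\ga^k\ge s}\de(\ga^k)^2\le C\big(1+\log\theta(p,1)-\log\theta(p,s)\big)$.
\end{enumerate}\end{prop}

\begin{proof} We write $o(1)$ for quantities tending to zero with $\eps$, uniformly in everything else. At the $k$th stage, $B_{\ga^k}(p)$ is rescaled to a unit ball $B_1$ carrying a harmonic map $u_{(k)}$ whose Gram matrix has mean $I$. We start from $u_{(0)}=u_1$, and pass to the next stage by
\[u_{(k+1)}=\ga^{-1}Tu_{(k)},\qquad T=\Big(\fint_{B_\ga}Q\Big)^{-1/2}.\]
Thus $u_{(k)}$ agrees with $u_{\ga^k}$ up to a rotation. Put $\de_k=\de(\ga^k)$. As long as the matrices $T$ have operator norm at most 2, the mean value inequality bounds $|\na u_{(k)}|$ by a dimensional constant. The Poincar\'e inequality then gives $|T-I|\le C_\ga\de_k$.

\smallskip\emph{Step 1.} We claim that $\de_k=o(1)$ for $\ga^k\ge s$. It suffices to show that, for any small $\de>0$, the bound $\de_k\le\de$ implies $\de_{k+1}\le\de$ once $\eps$ is small. Consider a sequence of examples with $\eps\to0$. The maps $u_{(k)}$ subconverge to a harmonic map $U$ on the Euclidean unit ball, whose Hessian has mean square at most $\de^2$. Hence $|U(y)-dU_0(y)|\le C\de\ga^2$ on $B_{4\ga}$. Choose $o(1)$-splitting maps $v$ converging to the identity. The Bochner estimate for the harmonic map $u_{(k)}-dU_0(v)$ on $B_{4\ga}$ gives $\de_{k+1}\le C\ga\de+o(1)$. This proves the claim if $\ga$ is small.

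It follows that every such limit $U$ is an orthogonal linear map, which gives (i). By the splitting theorem, the limit measure is a multiple of Lebesgue measure. So the push-forward of the volume by $u_{(k)}$ is weakly $o(1)$-close to such a multiple on the unit ball.

\smallskip\emph{Step 2.} Let $\Phi$ be formed from $u_{(k)}$, let $\bar\Phi$ be its mean on $B_1$, and put $a_k=\fint_{B_1}|\Phi-\bar\Phi|$. Then $a_k\le C\de_k$ and $|T-I|\le C_\ga a_k$. The solution of $\Delta w=-1$ on $B_1$ with zero boundary values is bounded, by Laplacian comparison from a point at distance 2 from $p$. By (\ref{Phi}) and duality, $\Phi$ therefore differs from its harmonic replacement by at most $C\de_k^2$ in mean. The gradient estimate bounds the oscillation of the replacement on $B_\ga$ by $C\ga(a_k+\de_k^2)$. Finally, the gradient of $\Phi(TX)-\Phi(X)$ is at most $C|T-I||\na^2u_{(k)}|$. We can thus fix $\ga$ so small that $a_{k+1}\le\frac12a_k+C\de_k^2$. Consequently
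\begin{equation}\label{sum}\textstyle\sum a_k\le C\sum\de_k^2+o(1).\end{equation}

There is a point of $B_1$ at which $|\Phi-\bar\Phi|\le a_k$, and so $|Q-I|\le Ca_k$. Orthonormalizing $X$ there gives a tuple $o$ with $|\Phi(o)-\bar\Phi|\le Ca_k$. Interpolation with the Sobolev-Poincar\'e inequality yields $\fint|\Phi-\Phi(o)|^2\le Ca_k^{2\vartheta}\de_k^{2-2\vartheta}$ for some $\vartheta\in(0,1)$. By Young's inequality,
\begin{equation}\label{err}
\fint_{B_1}|\Phi-\Phi(o)|\,\big(|\Phi-\Phi(o)|+|\na^2u_{(k)}|\big)\le Ca_k^\vartheta\de_k^{2-\vartheta}=o(1)(a_k+\de_k^2).
\end{equation}
We shall write $\sim$ for equality up to an error $o(1)(a_k+\de_k^2)$.

\smallskip\emph{Step 3.} Let $\rho$ be a smooth radial function on $\R^n$ of integral 1, positive for $|y|<\frac12$ and zero elsewhere. Put $\rho_\ga(y)=\ga^{-n}\rho(y/\ga)$. Then $\rho-\rho_\ga=\Delta\zeta$ for a smooth radial $\zeta$, which is likewise positive for $|y|<\frac12$ and zero elsewhere. Let $\mu_k$ be $\ga^{-nk}$ times the integral of $\rho(u_{(k)})$ over $B_{\ga^k}(p)$ in the original measure. By Step~1, $\theta(p,\ga^k)=(\omega_n+o(1))\mu_k$, where $\omega_n$ is the volume of the unit ball.

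Now write $u=u_{(k)}$ and $q=Q-I$, and scale the measure on $B_1$ so that $\int\rho(u)=1$. By (i), the functions $\rho(u)$ and $\zeta(u)$ have compact support in $B_1$, and $\rho_\ga(Tu)$ is supported in $B_\ga$. Define
\[M_k=2\int\zeta(u)|\na^2u|^2,\qquad b_k=\int\rho(u)\tr q,\qquad d_k=\log\det T^{-2}.\]
Then $c\,\de_{k+1}^2\le M_k\le C\de_k^2$ with $c>0$, and $b_k=o(1)$. Since $\Delta(\zeta(u))=\zeta_{ab}(u)Q_{ab}$, equations (\ref{Phi}) and (\ref{err}) give
\begin{equation}\label{one}
\int(\rho-\rho_\ga)(u)\tr q\ \sim\int\zeta_{ab}(u)Q_{ab}\tr q=M_k.
\end{equation}
Next, multiply the expression in Lemma~\ref{alg}(ii) by $\zeta_c(u)$ and integrate by parts. The term in $B_c$ disappears because $X_0u=0$. The term in $B_{ac}$ is negligible by skew-symmetry and (\ref{err}). We are left with $\int\zeta_{ab}(u)q_{ab}\sim\frac13M_k$. As $\Delta(\zeta(u))$ has integral zero, this means that
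\begin{equation}\label{two}
\int\rho_\ga(u)\sim1+\tfrac13M_k.
\end{equation}

The function $(\det T)\rho_\ga(Ty)-\rho_\ga(y)$ has Lebesgue integral zero and $C^1$ norm $O(a_k)$. Its integral against the push-forward measure is therefore $o(1)a_k$. Since $\mu_{k+1}/\mu_k=\int\rho_\ga(Tu)$, we deduce from (\ref{two}) that
\[\log\mu_{k+1}-\log\mu_k\sim\tfrac12d_k+\tfrac13M_k.\]
On the other hand, $\tr(TQT-I)=\tr q-d_k+O(a_k|q|+a_k^2)$. So (\ref{one}) gives
\[b_{k+1}\sim\int\rho_\ga(u)\tr q-d_k\sim b_k-M_k-d_k.\]

Sum the last two relations over the $k$ with $\ga^{k+1}\ge s$, and put $M=\sum M_k$. The terms in $b_k$ telescope, and by (\ref{sum}) the errors total $o(1)(1+M)$. The passage from the last scale to $s$ costs $o(1)$, by Step~1. Thus
\[\begin{array}{rcl}\log\det Q_s&=&-M+o(1)(1+M),\\[4pt]
\log\theta(p,s)-\log\theta(p,1)&=&-\frac16M+o(1)(1+M).\end{array}\]
Since $M\ge0$, both (ii) and (iii) follow.\end{proof}

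\begin{rem} The factor $\frac16$ can be checked on the product of $\R^3$ with a Gibbons-Hawking metric of potential $V$. In the usual coordinates $\det Q=V^{-3}$, while the circles have length proportional to $V^{-1/2}$.\end{rem}

\section{The Dirac inequality}

By a \emph{limit space} we mean a pointed measured Gromov-Hausdorff limit $(N,d,\m)$ of admissible manifolds $Y_i$, whose volume measures have been multiplied by constants. Tangent cones of limit spaces are again limit spaces. We pass to subsequences without comment, and use the following standard theory.

\begin{enumerate}
\item[(a)] $N$ is an $\RCD(0,n+1)$ space. Its \emph{essential dimension} is the largest $k$ for which $\R^k$ occurs as a tangent cone. This is the unique tangent cone at almost every point, $k$ is the dimension of the tangent module, and $k$ is lower semicontinuous under convergence \cite{CoN,Ki,BPS}. If $k=n$, the \emph{density}
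\[\ell(x)=\lim_{r\to0}\theta(x,r)/\omega_n\]
exists in $(0,\infty)$ on a set of full measure, on which $\m=\ell\,\cH^n$ \cite{AHT}.

\item[(b)] The second order calculus of \cite{Gi} is available, and we denote the metric tensor by $g$. Put $H(f)=\Delta f-\tr\na^2f$. If $k=n$, test functions satisfy the Bochner inequality \cite{Ha1}
\begin{equation}\label{han}\mathbf\Gamma_2(f)\ge\big(|\na^2f|^2+H(f)^2\big)\m.\end{equation}
For any $k$, a global harmonic function with zero Hessian is an affine function on the Euclidean factor of $N$ \cite{Gi2,Ha2}.

\item[(c)] Functions on $Y_i$ that are bounded in $W^{1,2}_{loc}$ subconverge strongly in $L^2_{loc}$. If their Laplacians are bounded in $L^2_{loc}$, the convergence is strong in $W^{1,2}_{loc}$ and the Hessians converge weakly. Inner products of strongly convergent gradients converge strongly in $L^1_{loc}$. Every compactly supported $W^{1,2}$ function on $N$ is a strong limit, and the approximations can be taken uniformly bounded, or uniformly Lipschitz, if the function is so. The same applies to sequences of limit spaces \cite{GMS,AH1,AH2}.

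\item[(d)] The heat kernel $p_t$ satisfies the Gaussian bounds of Li and Yau, with exponent arbitrarily close to $-d^2/4t$. The corresponding upper bounds hold for $\sqrt t\,|\na p_t|$ and $t|\Delta p_t|$ \cite{JLZ}. Heat kernels converge along with the spaces \cite{AHT}.
\end{enumerate}

Suppose that $N$ has essential dimension $n$. A \emph{chart} is a map $u$ from a ball in $N$ to $\R^n$ that is the limit of harmonic maps $u_i$, with uniformly bounded gradients, on balls in $Y_i$. It need not be injective. The Hessians of the $u_i$ are bounded in $L^2_{loc}$, and the Gram matrices $Q_i$ converge strongly in $L^2_{loc}$ to the Gram matrix $Q\in W^{1,2}_{loc}$ of $u$. In particular, parts (i) and (ii) of Proposition~\ref{mass} pass to charts that are limits of $\eps$-splitting maps.

On the set $\det Q>0$ we define a vector field $H$ by $\ip{H,\na u^a}=H(u^a)$. We let $\kappa_{ab}$ denote the weak $L^2_{loc}$ limit of $\na^2u_i^b(X_a,X_0)$, which plays the role of the curvature of a circle bundle. A function is \emph{carried} by the chart if it lies in $W^{1,2}\cap L^\infty$, has compact support in the ball, and vanishes almost everywhere on $\{\det Q<c\}$ for some $c>0$.

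\begin{prop}\label{dirac} If $f$ is carried by a chart, then for some $c'>0$
\[\int|\na f|^2+c'\int f^2|\kappa|^2\le\int|\na f-fH|^2.\]
In particular, $\int\ip{\na(f^2),H}\le\int f^2|H|^2$.\end{prop}

\begin{proof} Suppose that $w_i\to w$ in $L^2_{loc}$, with bounded $W^{1,2}_{loc}$ norms. We claim that
\begin{equation}\label{weak}X_aw_i\wk\ip{\na u^a,\na w},\qquad X_0w_i\wk0\end{equation}
weakly in $L^2_{loc}$. Test against compactly supported, uniformly Lipschitz functions $\phi_i$ converging strongly in $W^{1,2}$, and use $\int\phi_iX_\al w_i=-\int w_iX_\al\phi_i$. The first assertion is then immediate. For the second, $(X_0\phi_i)^2$ is the Gram determinant of the gradients of $n+1$ functions. It tends to zero in $L^1$, because the tangent module of $N$ has dimension $n$.

Take a smooth $\chi\colon\R\to[0,1]$ that vanishes on $(-\infty,c/2]$ and equals 1 on $[c,\infty)$, and put $\chi_i=\chi(\det Q_i)$. Multiplying bounded approximations of $f$ by $\chi_i$, we obtain compactly supported functions $f_i$, bounded in $W^{1,2}\cap L^\infty$ and tending to $f$ in $L^2$. The spinors $s_i=f_i\,e\cdot\psi$ are bounded in $W^{1,2}$. By Lemma~\ref{alg}(i),
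\[Ds_i=y_i^aX_a\cdot e\cdot\psi-(ef_i)\psi+f_i\textstyle\sum_k(X_0\Phi_k)F_k(X),\]
where $y^a_iX_a$ is the part of $\na f_i-f_iH$ orthogonal to $e$. By (\ref{christ}) and (\ref{weak}), the $y_i^a$ converge weakly to the functions $y^a$ for which $y^a\na u^a=\na f-fH$. Choose $z_i^a\to y^a$ \emph{strongly} in $L^2$, supported in a slightly smaller ball and in $\{\det Q_i\ge c/2\}$. Write
\[Ds_i=v_i+\nu_i,\qquad v_i=z_i^aX_a\cdot e\cdot\psi.\]
Then $\|v_i\|^2\to\int|\na f-fH|^2$. The remainder $\nu_i$ is a finite sum of terms $w_iF(X)$, in which $w_i\wk0$ has bounded support, and $F$ is a fixed equivariant function with compact support in the independent tuples.

There is no reason for $\nu_i$ to be small in $L^2$, but it can be removed at no cost. The operator $D$ is self-adjoint with domain $W^{1,2}$, and $\|Ds\|=\|\na s\|$ by the Lichnerowicz formula. So the spinors
\[\sigma_i=(D+\sqrt{-1})^{-1}\nu_i,\qquad t_i=(D-\sqrt{-1})^{-1}\sigma_i\]
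are bounded in $W^{1,2}$. The functions $\ip{F(X),t_i}$ subconverge strongly in $L^2_{loc}$. Indeed, if $t_i$ is truncated at any fixed length then they are bounded in $W^{1,2}_{loc}$. The truncation error is uniformly small, as $|t_i|$ is bounded in $L^p_{loc}$ for some $p>2$ by the Sobolev inequality. It follows that
\[\|\sigma_i\|^2=\int\ip{\nu_i,t_i}\to0.\]
Since $D(s_i-\sigma_i)=v_i+\sqrt{-1}\,\sigma_i$, we conclude that
\begin{equation}\label{energy}\|\na(s_i-\sigma_i)\|^2\to\int|\na f-fH|^2.\end{equation}

Put $e_0=e$ and $e_a=(Q_i^{-1/2})_{ab}X_b$. The spinors $e_\beta\cdot\psi$ are orthonormal, so the left-hand side of (\ref{energy}) is at least the sum of the squared $L^2$ norms of the functions
\[\chi_i\ip{\na_{e_a}(s_i-\sigma_i),e_\beta\cdot\psi}.\]
The contributions of $\sigma_i$ tend weakly to zero, as we see by integrating by parts. Those of $s_i$ are $\chi_i\,e_af_i$ for $\beta=0$, and $-\chi_if_i(Q_i^{-1/2})_{bc}\na^2u_i^c(e_a,e)$ for $\beta=b$. Their weak limits are the components of $\na f$ in an orthonormal frame, and the entries of $-f(\det Q)^{-1/2}Q^{-1/2}\kappa\,Q^{-1/2}$. Lower semicontinuity of the norm completes the proof.\end{proof}

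\section{The density}

In this section and the next, $N$ is a \emph{compact} limit space of essential dimension $n$ with $\m(N)=1$, and $\la=\log\ell$. Our first task is to identify $H$ with the gradient of $\la$, so that Proposition~\ref{dirac} becomes a weak form of the inequality $\Delta\ell\ge0$. The argument adapts the commutator estimate of \cite{AT}; see \cite{BGHZ,Re} for related formulae. Set
\[k_t(x)=p_{2t}(x,x),\qquad\la_t=-\log\big((8\pi t)^{n/2}k_t\big).\]
These functions are Lipschitz. By (a) and (d), $\la_t\to\la$ almost everywhere as $t\to0$.

\begin{lemma}\label{comm} If $f$ is Lipschitz with bounded Laplacian, then $\ip{\na f,\na\la_t}\to H(f)$ in $L^2$.\end{lemma}

\begin{proof} Fix $x$, write $p=p_s(x,\cdot)$ and $p'=p_{2t-s}(x,\cdot)$, and consider $J(s)=\int p\ip{\na f,\na p'}$. The eigenfunction expansion shows that $J(s)\to\frac12\ip{\na f,\na k_t}$ as $s\to0$, in $L^2$ with respect to $x$. Also $J(t)=-\frac12\int p_t^2\Delta f$. Differentiating $J$ and using the definition of the Hessian, we find that
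\[\ip{\na f,\na k_t}=-\int p_t^2\Delta f+2\int_0^t\!\!\int\Big(2\na^2f(\na p,\na p')-\big(\ip{\na p,\na p'}+p\Delta p'\big)\Delta f\Big)d\m\,ds.\]
Let $F\in L^2$ be the maximal function of $|\na^2f|+|\Delta f|$. By (d), the inner integral is at most $C(st)^{-1/2}k_t(x)F(x)$ in absolute value. Hence $|\ip{\na f,\na\la_t}|\le CF$, and it suffices to find the limit almost everywhere.

For almost every $x$ there are test functions $v^a$ whose blow-ups at $x$ converge to orthonormal linear functions on $\R^n$, and a constant symmetric matrix $A$, such that the mean squares of $\na^2f-A_{ab}\,dv^a\otimes dv^b$ and $\Delta f-\Delta f(x)$ over $B_r(x)$ tend to zero. Rescale by $\sqrt t$. By (c), (d) and the bounds just used, the limit can be computed from the same formula on $\R^n$, with $\na^2f$ and $\Delta f$ replaced by the constants $A$ and $\Delta f(x)$. There the coefficient $\ip{\na p,\na p'}+p\Delta p'$ has integral zero, and $\int\partial_ap\,\partial_bp'=\de_{ab}k_t/4t$. Thus $\ip{\na f,\na\log k_t}\to\tr A-\Delta f(x)$.\end{proof}

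\begin{cor}\label{chain} Let $\beta$ be a bounded $C^1$ function with bounded derivative.
\begin{enumerate}
\item[(i)] The vector field $H$ is independent of the chart. If $f$ is carried by a chart then so is $f\beta(\la)$, and its gradient is $\beta(\la)\na f+f\beta'(\la)H$.
\item[(ii)] $\la\in L^2$, and $\int\la\,\Delta f=-\int H(f)$ for every $f$ as in Lemma~\ref{comm}.
\end{enumerate}\end{cor}

\begin{proof} Apply the lemma to the components of a chart, multiplied by a cut-off function with bounded Laplacian. We find that $\na\la_t\to H$ in $L^2_{loc}$ on each set $\{\det Q\ge c\}$. Part (i) follows by taking the limit of $f\beta(\la_t)$.

The lemma also gives $\int\beta(\la)\Delta f=-\int\beta'(\la)H(f)$. By (\ref{han}), $\|H(f)\|\le\|\Delta f\|$. So $\beta(\la)$ has variance at most 1 whenever $|\beta'|\le1$. Letting $\beta$ tend to the identity, we obtain (ii).\end{proof}

Now write $p_t(x,\cdot)=(4\pi t)^{-n/2}e^{-f}$, and consider the corrected entropy
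\[\cW(x,t)=\int\big(t|\na f|^2+f-n-2\la\big)\,p_t\,d\m.\]
It is continuous in $x$. If $P_t$ denotes the heat semigroup, then by (d)
\begin{equation}\label{size}\big|\cW(x,t)-\log\theta(x,\sqrt t)+2P_t\la(x)\big|\le C.\end{equation}
Let $I=\int|\na f|^2p_t=\int p_t\Delta f$. The time derivative of $\int fp_t$ is $I-n/2t$, and that of $I$ is $-2\int p_t\,d\mathbf\Gamma_2(f)$, as in \cite{KuL}. By Corollary~\ref{chain}(ii), the derivative of $\int\la\,p_t$ is $-\int H(p_t)=\int p_tH(f)$. Hence
\[\partial_t\cW=2\int p_t\tr\na^2f-\frac n{2t}-2t\int p_t\,d\mathbf\Gamma_2(f).\]
Using (\ref{han}) and $|g|^2=n$, we arrive at
\begin{equation}\label{mono}
\partial_t\cW\le-2t\int\Big(\Big|\na^2f-\frac g{2t}\Big|^2+H(f)^2\Big)p_t\,d\m.
\end{equation}
For $A\in\R$, define the compact set
\[K_A=\{x\in N:\cW(x,t)\le A\hbox{ for all }t>0\}.\]

\begin{cor}\label{bound} The function $\la$ is essentially bounded above, and $\la\le C-A$ almost everywhere outside $K_A$, with $C$ independent of $A$. For each $A$, the ratio $\theta(x,r)$ is bounded above for $x\in K_A$ and $r>0$.\end{cor}

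\begin{proof} By (\ref{size}), $\cW(x,0+)\le C-\la(x)$ for almost every $x$. This gives the second assertion. It also gives the first, since $\cW(x,0+)\ge\cW(x,1)$ and the latter is bounded on $N$. The third now follows from (\ref{size}).\end{proof}

\section{Tangent cones}

We shall show that charts are non-degenerate on almost all of $K_A$, in the sense of capacity. Call a point $y$ of a limit space $N'$ a \emph{vertex} if $h_y=\frac12d(y,\cdot)^2$ satisfies
\[\Delta h_y=n,\qquad\na^2h_y=g.\]
The essential dimension of $N'$ is allowed to be less than $n$. The first equation makes $\theta(y,r)$ constant in $r$. The second implies that the flow of $\na h_y$ consists of homotheties, by the contraction theorem of \cite[Theorems 3.12, 3.14]{Ha2} applied to $\pm h_y$. Thus $(N',y)$ is invariant under rescaling.

\begin{lemma}\label{gap} There exists $\eps_0>0$ such that a limit space $N'$ with a vertex $y$ is $\R^n$ if either \textup{(i)} it splits off $\R^{n-2}$, or \textup{(ii)} it is $\eps_0$-Euclidean at $(y,1)$.\end{lemma}

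\begin{proof} Let $Y_i\to N'$ be admissible.

(i) Choose splitting maps to $\R^{n-2}$, on balls of radii tending to infinity, whose Hessians tend to zero in $L^2_{loc}$. By the Poincar\'e inequality, the $G$-orbit of the tuple of gradients converges locally in measure to a fixed orbit of orthonormal tuples. This orbit is free. So there is a smooth equivariant map of compact support that assigns an orthonormal basis to each nearby tuple. It provides bounded vector fields $V_0,\dots,V_n$ on $Y_i$ with $\na V_\al\to0$ in $L^2_{loc}$, which are orthonormal outside sets whose measure tends locally to zero.

Write $h=h_y$. There are locally uniformly Lipschitz functions $h_i\to h$ with $\Delta h_i\to n$ in $L^2_{loc}$. To find them on a given ball, cut off $h$, approximate its image under $1-\Delta$ by bounded smooth functions, and apply $(1-\Delta)^{-1}$. The Hessians $\na^2h_i$ are bounded in $L^2_{loc}$. For $\phi_i$ uniformly Lipschitz with bounded support, the vanishing of the Ricci tensor gives
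\[\int\ip{\na(V_\al h_i),\na\phi_i}=\int\na^2h_i(V_\al,\na\phi_i)+o(1)=\int(\Delta h_i-n)\operatorname{div}(\phi_iV_\al)+o(1),\]
and this tends to zero. Hence $V_\al h_i$ converges to a harmonic function $w_\al$ on $N'$, and
\[\textstyle\sum w_\al^2=|\na h|^2=2h.\]
Taking Laplacians, $\sum|\na w_\al|^2=n$. By the Bochner inequality each $w_\al$ has zero Hessian, and so is an affine function on the Euclidean factor of $N'$. But then $h$ is a function on that factor, which must be all of $N'$. Its dimension is $\Delta h=n$.

(ii) The hypothesis holds at every scale. If $\eps_0$ is small, then for each $s>0$ Proposition~\ref{mass} applies to $Y_i$ for large $i$. As $\theta(y,\cdot)$ is constant, the sum in part (iii) of that proposition is eventually bounded independently of $s$. We can therefore choose scales and indices along which $\de\to0$ and the rescaled manifolds still converge to $N'$. The limit is a harmonic map $B_1(y)\to\R^n$ with $Q=I$. Blowing it up at $y$ gives such a map on the whole of $N'$. Thus $N'$ splits off $\R^n$, and (i) applies.\end{proof}

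Let $S_A$ be the set of points of $K_A$ at which some tangent cone is not $\R^n$.

\begin{lemma}\label{strat} The Hausdorff dimension of $S_A$ is at most $n-3$.\end{lemma}

\begin{proof} On $K_A$, the function $E(x,t)=\cW(x,0+)-\cW(x,t)$ is finite and tends to zero with $t$. Suppose that $r_j\to0$, that $(N,d/r_j,x_j)\to(N',y)$, and that $E(x_j,Rr_j^2)\to0$ for every $R$. We claim that $y$ is a vertex. Let $f$ be defined as before from the heat kernel of $N'$ based at $y$. By (\ref{mono}), (c) and (d), we have $\na^2f=g/2t$ and $\Delta f=n/2t$ for almost every $t$. The heat equation then reads
\[\partial_t(tf)=f-t|\na f|^2,\]
and the right-hand side has zero gradient. So $tf(z,t)-tf(y,t)$ is independent of $t$. Letting $t\to0$, the Gaussian bounds identify it with $\frac14d(y,z)^2$. This proves the claim.

In particular, the base point of any tangent cone at $x\in K_A$ is a vertex. The set of tangent cones at $x$ is connected, and $\R^n$ can only be an isolated member of it by Lemma~\ref{gap}(ii). Thus \emph{no} tangent cone at a point of $S_A$ is $\R^n$.

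Suppose that $\cH^s(S_A)>0$ with $s>n-3$. By Egorov's theorem there is a compact $K\subset S_A$ with $0<\cH^s(K)<\infty$ on which $E(\cdot,t)\to0$ uniformly. Blow up at a point where $K$ has positive upper density for the Hausdorff content $\cH^s_\infty$. By upper semicontinuity of the content, we obtain a tangent cone $N'$ whose vertices form a set of positive $\cH^s$ measure.

Write $N'=\R^k\times N''$, where $N''$ contains no line. If $y,y'$ are vertices, then $h_y-h_{y'}$ is harmonic with zero Hessian, and so is a function on $\R^k$. This forces $y$ and $y'$ to have the same projection to $N''$. Hence $k\ge s$, so that $k\ge n-2$. Lemma~\ref{gap}(i) now gives $N'=\R^n$, which is a contradiction.\end{proof}

\begin{prop}\label{nondeg} There is a countable family of charts on $N$ with the following property. For every $A$, each $x\in K_A\setminus S_A$ lies in the half-size ball of one of these charts, for which $\liminf_{r\to0}\det Q_r(x)>0$.\end{prop}

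\begin{proof} Take centres in a countable dense set, rational radii and integers $j$. Whenever the corresponding balls in $Y_i$ admit $(1/j)$-splitting maps to $\R^n$ for all large $i$, select a limit of such maps along a diagonal subsequence. All tangent cones at $x$ are $\R^n$, so Proposition~\ref{mass}(ii) applies to one of these charts on all small balls centred at $x$. It is thus enough to bound $\theta(x,r)$ from below as $r\to0$.

Fix $R$ so that $p_{r^2}(x,\cdot)$ gives mass at least $\frac78$ to $B_{Rr}(x)$, and fix a small $\eps$. We claim that $N$ is $\eps$-Euclidean at $(y,s)$ for all $s\le r$, and for all $y\in B_{Rr}(x)$ outside a set whose relative measure tends to zero with $r$. This is the usual propagation argument \cite{BPS}. Take splitting maps with error tending to zero on $B_{R'r}(x)$, where $R'\to\infty$ slowly. Discard the points at which the maximal function of $|Q-I|$ exceeds a threshold tending slowly to zero. Any limit of rescalings at the remaining points has a global harmonic map to $\R^n$ with $Q=I$. It splits off $\R^n$, and so equals $\R^n$ by (a).

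At these points $y$, Proposition~\ref{mass}(ii) gives $\theta(y,s)\le2\theta(y,r)\le C\theta(x,r)$ for all $s\le r$. So, for small $r$, we have $\la\le\log\theta(x,r)+C$ on a set of heat kernel mass $\frac34$. Elsewhere $\la$ is bounded above, and therefore
\[P_{r^2}\la(x)\le\tfrac34\log\theta(x,r)+C.\]
Finally, (\ref{size}) gives $A\ge\cW(x,r^2)\ge-\frac12\log\theta(x,r)-C$.\end{proof}

\section{The limit structure}

We can now carry out Bochner's argument.

\begin{prop}\label{const} On a compact limit space $N$ of essential dimension $n$, the measure $\m$ is a constant multiple of $\cH^n$, and $N$ is an $\RCD(0,n)$ space.\end{prop}

\begin{proof} Fix $b>0$. Let $\beta(\la)=(e^\la-b)_+^2$, modified above the essential supremum of $\la$ so that Corollary~\ref{chain} applies. Then $\beta'(\la)\ge2\beta(\la)$ almost everywhere. By Corollary~\ref{bound}, we may choose $A$ so that $\beta(\la)$ and $\beta'(\la)$ vanish almost everywhere outside $K_A$.

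We have $\cH^{n-2}(S_A)=0$, and $\m(B_r(x))\le Cr^n$ for $x\in K_A$. Hence $S_A$ has zero $W^{1,2}$ capacity. For the $j$th chart of Proposition~\ref{nondeg}, let $w_j$ be $\det Q$ multiplied by a cut-off function equal to 1 on the half-size ball. The means of a $W^{1,2}$ function over small balls converge, outside a set of zero capacity, to a quasi-continuous representative \cite{KL}. So there is an open set $O$, of arbitrarily small capacity, such that all the $w_j$ are continuous on $N\setminus O$ and one of them is positive at each point of $K_A\setminus O$. By compactness, $\max_{j\le J}w_j\ge2c$ on $K_A\setminus O$ for some $J$ and some $c>0$. Put
\[v_j=(w_j-c)_+,\qquad\xi_j=v_j\big/\max\big\{c,(v_1^2+\dots+v_J^2)^{1/2}\big\}.\]
Each $\xi_j$ is carried by a chart, and $\sum\xi_j^2=1$ on $K_A\setminus O$.

Choose $\chi\colon N\to[0,1]$ vanishing on $O$, with $\|1-\chi\|_{W^{1,2}}$ small, and let $f=\chi\beta(\la)$. By Corollary~\ref{chain}(i), each $f\xi_j$ is carried by a chart, and
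\[f^2=\textstyle\sum(f\xi_j)^2,\qquad\na f=\beta\na\chi+\chi\beta'H.\]
The last inequality of Proposition~\ref{dirac} is linear in $f^2$, so it holds for $f$. It reads
\[\int\chi^2(2\beta\beta'-\beta^2)|H|^2\le-2\int\chi\beta^2\ip{\na\chi,H}.\]
Since $2\beta\beta'-\beta^2\ge3\beta^2$, we obtain $\|\chi\beta H\|\le C\|\na\chi\|$, and hence $\|\na(\chi\beta^2)\|\le C\|\na\chi\|$. The constant is independent of $O$. Letting the capacity of $O$ tend to zero, we see from the Poincar\'e inequality that $\beta(\la)$ is constant. As $b$ was arbitrary, so is $\la$.

Lemma~\ref{comm} and an integration by parts now give $H(f)=0$ for test functions $f$. By (\ref{han}), $\mathbf\Gamma_2(f)\ge\frac1n(\Delta f)^2\m$, so $N$ is $\RCD(0,n)$ \cite{EKS}. The Bishop-Gromov inequality bounds $\theta(x,r)$ below for $r\le1$. Thus $\cH^n\ll\m$, and $\m=\ell\,\cH^n$ on the whole of $N$.\end{proof}

In other words, $N$ is \emph{non-collapsed} of dimension $n$ in the sense of \cite{DG}. For such spaces volume is continuous under Gromov-Hausdorff convergence, tangent cones are non-collapsed metric cones, and the points at which no tangent cone splits off $\R^{k+1}$ form a set of dimension at most $k$. In addition $H=0$ \cite{Ha1}. The next result does not require compactness, and will also be applied to tangent cones.

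\begin{prop}\label{smooth} Let $N$ be a limit space that is non-collapsed of dimension $n$, and let $\cR$ be the set of points at which $\R^n$ is a tangent cone. Then $\cR$ is open, and is a smooth Ricci-flat manifold that locally admits a parallel spinor. No tangent cone at a point outside $\cR$ splits off $\R^{n-2}$.\end{prop}

\begin{proof} The tip of each tangent cone is a vertex, so the last assertion is Lemma~\ref{gap}(i). Let $x\in\cR$. By volume convergence and the Bishop-Gromov inequality, all small balls near $x$ have almost Euclidean volume, and are therefore almost Euclidean. Lemma~\ref{gap}(ii) shows that $\cR$ is open.

Take a chart about $x$ that is a limit of splitting maps with small error. At every nearby centre and every small scale, Proposition~\ref{mass}(ii) bounds $\det Q_r$ below by a number close to 1, while $\tr Q_r\le n(1+\eps)^2$. So $Q_r$ and $Q$ are uniformly close to $I$, and Proposition~\ref{mass}(i) shows that $u$ is bi-Lipschitz near $x$. Its image is open, since a neighbourhood of $x$ is a topological manifold by the Reifenberg theorem \cite{CC}. In these coordinates the metric tensor $g=Q^{-1}$ lies in $W^{1,2}$ and is uniformly close to $I$. The equation $H=0$ says that the coordinates are harmonic for $g$.

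On $Y_i$, let $\Theta_i$ be the array of components of $\psi\otimes_\R\psi$ in the frame $(e_\al)$ used in the proof of Proposition~\ref{dirac}. The functions $\chi_i\Theta_i$ are bounded in $W^{1,2}_{loc}$. They converge to a map $\Theta$ with values in the orbit of $\psi_0\otimes\psi_0$, whose isotropy algebras are the conjugates of $\fg$. Since $\psi$ is parallel, $X_a\Theta_i$ is given by the action of the connection form of the frame. By (\ref{christ}) and (\ref{weak}), the components $\ip{\na_{X_a}e_b,e_c}$ converge weakly, after multiplication by $\chi_i$, to those of the Levi-Civita form $\Gamma$ of $g$. The weak limits of the other components are linear in $\kappa$. But $\kappa=0$ by Proposition~\ref{dirac}, because $H=0$. Hence
\begin{equation}\label{parallel}d\Theta+\Gamma\cdot\Theta=0.\end{equation}

The curvature $R=d\Gamma+\Gamma\wedge\Gamma$ lies locally in $W^{-1,2}+L^1$. Such distributions can be multiplied by bounded $W^{1,2}$ functions, and the usual identities hold by mollification. Differentiating (\ref{parallel}) gives $R\cdot\Theta=0$. So (\ref{Omega}) holds for $R$, with $\Omega$ a smooth function of $\Theta$. Contracting, and using the first Bianchi identity,
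\[R_{abad}=\tfrac12\Omega_{adef}R_{abef}=0.\]
In harmonic coordinates this is a system $\partial_c(g^{cd}\partial_dg_{ab})=F_{ab}(g,\partial g)$, with $F$ quadratic in $\partial g$. A weak solution of small oscillation is smooth \cite{Gia}. The Sobolev-to-Lipschitz property identifies $d$ locally with the distance of $g$, and (\ref{parallel}) provides the spinor.\end{proof}

Collecting these facts, we obtain the general result.

\begin{thm}\label{thm1} Let $Y_i$ be closed connected Riemannian spin manifolds of dimension $n+1\ge4$, each with a non-zero parallel spinor. Suppose that they converge in the Gromov-Hausdorff sense to a compact space $N$ of essential dimension $n$. Then
\begin{enumerate}
\item[(i)] the normalized volume measures converge to $\cH^n/\cH^n(N)$, and $(N,d,\cH^n)$ is an $\RCD(0,n)$ space;
\item[(ii)] there is a closed set $\cS\subset N$ of Hausdorff dimension at most $n-3$ whose complement $\cR$ is a smooth connected Ricci-flat $n$-manifold, locally admitting a parallel spinor;
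\item[(iii)] outside a set of dimension at most $n-4$, each point of $\cS$ has $\R^{n-3}\times(\R^3/\pm1)$ as a tangent cone. If $\cR$ is orientable, then $\cS$ itself has dimension at most $n-4$.
\end{enumerate}\end{thm}

\begin{proof} Proposition~\ref{const} applies to every subsequential limit measure, and gives (i). Part (ii) follows from Proposition~\ref{smooth} and the stratification. The set $\cR$ is connected because $\cS$ has zero capacity, so that the indicator function of a component lies in $W^{1,2}(N)$ and has zero gradient.

Outside a set of dimension at most $n-4$, each point of $\cS$ has a tangent cone $\R^{n-3}\times C(Z)$. At points off its axis, the tangent cones of this space split off $\R^{n-2}$. By Proposition~\ref{smooth}, it is smooth and Ricci-flat there. Hence $Z$ is a closed connected surface of curvature 1. It is not the sphere, so it is the projective plane. The coordinates of Proposition~\ref{smooth} satisfy uniform elliptic estimates, so the convergence to the tangent cone is smooth off the axis. An orientation-reversing loop in the cone then gives one in $\cR$.\end{proof}

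We return to exceptional holonomy. The stabilizer in $G_2$ of a line in $\R^7$ is $SU(3)\rtimes\Z_2$, with $\Z_2$ acting on the orthogonal hyperplane $\C^3$ by conjugation. This group is also the stabilizer in $O(6)$ of the restriction $\Psi^+=\operatorname{Re}(dz^1\wedge dz^2\wedge dz^3)$ of the 3-form. Likewise, the stabilizer in $Spin(7)$ of a line is $G_2\times\{\pm1\}$, which is the stabilizer in $O(7)$ of the restricted 4-form.

\begin{thm}\label{thm2} Let $N$ be a compact Gromov-Hausdorff limit, of essential dimension 6, of closed 7-manifolds with torsion-free $G_2$ structures. Then $N$ is smooth outside a closed set $\cS$ of dimension at most 3, and the holonomy group of $\cR=N\setminus\cS$ is contained in $SU(3)\rtimes\Z_2$. Either $\cR$ is Calabi-Yau and $\cS$ has dimension at most 2, or $\cR$ is the quotient of a connected Calabi-Yau 3-fold by a free antiholomorphic isometric involution.

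In the same way, the regular part of a compact limit of essential dimension 7 of closed $Spin(7)$ manifolds has holonomy contained in $G_2\times\{\pm1\}$.\end{thm}

Here Calabi-Yau means that the holonomy lies in $SU(3)$; the metric is incomplete unless $\cS$ is empty.

\begin{proof} Let $\varphi_i$ be the 3-forms. Cover $\cR$ by countably many of the smooth charts above, all defined along one subsequence. In each, the limits of $\varphi_i(X_a,X_b,X_c)$ define a 3-form $\Psi^+$. Its components in the orthonormal frame are equivariant functions of $\Theta$, so it is parallel by (\ref{parallel}). At each point it is equivalent to the restriction of the $G_2$ form to a hyperplane.

If $u,v$ are overlapping charts, then
\[\na v_i^a-\frac{\partial v^a}{\partial u^b}(u_i)\,\na u_i^b\to0\qquad\hbox{in }L^2_{loc},\]
by the convergence of inner products in (c). The local definitions of $\Psi^+$ therefore agree, and the holonomy group is as stated. A choice of orientation reduces it to $SU(3)$, and reversing the orientation conjugates the complex structure. The alternative follows from Theorem~\ref{thm1}(iii). For $Spin(7)$, use the 4-form instead.\end{proof}

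\begin{cor} A closed connected Riemannian 6-manifold is a Gromov-Hausdorff limit of closed 7-manifolds with torsion-free $G_2$ structures if and only if its holonomy group is contained in $SU(3)\rtimes\Z_2$.\end{cor}

\begin{proof} Necessity is Theorem~\ref{thm2}. Conversely, let $\hat N$ be the orientation cover, and let $\Z_2$ act on $S^1$ by reflection. The holonomy of $(\hat N\times S^1)/\Z_2$ lies in $G_2$, and the circle can be made arbitrarily short.\end{proof}

\begin{ex} Singularities of codimension three occur even when the holonomy equals $G_2$. Joyce \cite{Jo} resolves an orbifold $\T^7/\Z_2^3$, on which the group acts by sign changes and translations of the coordinates. One generator changes the signs of $x_4,\dots,x_7$. The construction allows the $x_7$ circle to have any length, and the resolutions converge to the flat orbifold. A diagonal sequence converges to $\T^6/\Z_2^3$, which has 3-dimensional strata modelled on $\R^3\times(\R^3/\pm1)$. In the local double cover $\C^3$, such a stratum is a special Lagrangian plane fixed by conjugation.\end{ex}

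\begin{ex} Compactness cannot be dropped. The product of $\R^3$ with a sufficiently small hyperk\"ahler resolution of $\C^2/\Z_k$ converges, as $k\to\infty$, to $\R^3\times(\C^2/S^1)$. This limit is not Ricci-flat, and its density is proportional to the distance from the singular set. Incomplete examples with full holonomy are obtained by dividing the circle-invariant metrics of \cite{AS} by cyclic groups of increasing order. The density is then proportional to $1/t$, where $t$ is the Killing potential of that paper.\end{ex}

\begin{rem} Our results concern the limit space, and do not describe the regions of $Y_i$ in which curvature concentrates. The picture of \cite{AW} suggests that these should include families of Taub-NUT spaces along special Lagrangian submanifolds of $\cR$, whose effect on the density vanishes in the limit. We do not prove this, nor that the completion of the Calabi-Yau manifold in Theorem~\ref{thm2} is a complex variety.\end{rem}

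\begin{thebibliography}{99}

\bibitem{AH1} L.~Ambrosio, S.~Honda, New stability results for sequences of metric measure spaces with uniform Ricci bounds from below, in \emph{Measure Theory in Non-Smooth Spaces}, De Gruyter, 2017.

\bibitem{AH2} L.~Ambrosio, S.~Honda, Local spectral convergence in $\RCD^*(K,N)$ spaces, Nonlinear Anal. 177 (2018).

\bibitem{AHT} L.~Ambrosio, S.~Honda, D.~Tewodrose, Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces, Ann. Global Anal. Geom. 53 (2018).

\bibitem{AT} L.~Ambrosio, D.~Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, Anal. PDE 7 (2014).

\bibitem{AS} V.~Apostolov, S.~Salamon, K\"ahler reduction of metrics with holonomy $G_2$, Comm. Math. Phys. 246 (2004).

\bibitem{AW} M.~Atiyah, E.~Witten, M-theory dynamics on a manifold of $G_2$ holonomy, Adv. Theor. Math. Phys. 6 (2002).

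\bibitem{BGHZ} C.~Brena, N.~Gigli, S.~Honda, X.~Zhu, Weakly non-collapsed RCD spaces are strongly non-collapsed, J. Reine Angew. Math. 794 (2023).

\bibitem{BPS} E.~Bru\`e, E.~Pasqualetto, D.~Semola, Rectifiability of $\RCD(K,N)$ spaces via $\de$-splitting maps, Ann. Fenn. Math. 46 (2021).

\bibitem{CC} J.~Cheeger, T.~Colding, On the structure of spaces with Ricci curvature bounded below I--III, J. Differential Geom. 46 (1997), 54 (2000).

\bibitem{CJN} J.~Cheeger, W.~Jiang, A.~Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).

\bibitem{ChN} J.~Cheeger, A.~Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, Ann. of Math. 182 (2015).

\bibitem{CT} J.~Cheeger, G.~Tian, Curvature and injectivity radius estimates for Einstein 4-manifolds, J. Amer. Math. Soc. 19 (2006).

\bibitem{CoN} T.~Colding, A.~Naber, Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications, Ann. of Math. 176 (2012).

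\bibitem{DG} G.~De Philippis, N.~Gigli, Non-collapsed spaces with Ricci curvature bounded from below, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{EKS} M.~Erbar, K.~Kuwada, K.-T.~Sturm, On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces, Invent. Math. 201 (2015).

\bibitem{Fo} L.~Foscolo, ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface, J. Differential Geom. 112 (2019).

\bibitem{FHN} L.~Foscolo, M.~Haskins, J.~Nordstr\"om, Complete noncompact $G_2$-manifolds from asymptotically conical Calabi-Yau 3-folds, Duke Math. J. 170 (2021).

\bibitem{Gia} M.~Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton Univ. Press, 1983.

\bibitem{Gi} N.~Gigli, Nonsmooth differential geometry, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{Gi2} N.~Gigli, The splitting theorem in non-smooth context, arXiv:1302.5555.

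\bibitem{GMS} N.~Gigli, A.~Mondino, G.~Savar\'e, Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows, Proc. London Math. Soc. 111 (2015).

\bibitem{GW} M.~Gross, P.~M.~H.~Wilson, Large complex structure limits of K3 surfaces, J. Differential Geom. 55 (2000).

\bibitem{Ha1} B.-X.~Han, Ricci tensor on $\RCD^*(K,N)$ spaces, J. Geom. Anal. 28 (2018).

\bibitem{Ha2} B.-X.~Han, Characterizations of monotonicity of vector fields on metric measure spaces, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{JLZ} R.~Jiang, H.~Li, H.~Zhang, Heat kernel bounds on metric measure spaces and some applications, Potential Anal. 44 (2016).

\bibitem{Jo} D.~Joyce, \emph{Compact Manifolds with Special Holonomy}, Oxford Univ. Press, 2000.

\bibitem{KM} S.~Kachru, J.~McGreevy, M-theory on manifolds of $G_2$ holonomy and type IIA orientifolds, J. High Energy Phys. 06 (2001).

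\bibitem{KL} J.~Kinnunen, V.~Latvala, Lebesgue points for Sobolev functions on metric spaces, Rev. Mat. Iberoamericana 18 (2002).

\bibitem{Ki} Y.~Kitabeppu, A sufficient condition to a regular set being of positive measure on RCD spaces, Potential Anal. 51 (2019).

\bibitem{KuL} K.~Kuwada, X.-D.~Li, Monotonicity and rigidity of the $W$-entropy on $\RCD(0,N)$ spaces, Manuscripta Math. 164 (2021).

\bibitem{Lo} J.~Lott, The collapsing geometry of almost Ricci-flat 4-manifolds, Comment. Math. Helv. 95 (2020).

\bibitem{Mi} V.~Minerbe, A mass for ALF manifolds, Comm. Math. Phys. 289 (2009).

\bibitem{NT} A.~Naber, G.~Tian, Geometric structures of collapsing Riemannian manifolds II, J. Reine Angew. Math. 744 (2018).

\bibitem{Re} T.~Ren, The regular set of Ricci limit spaces, arXiv:2610.41449.

\bibitem{SC} \emph{Scalar curvature distribution, collapse and mixed tangent cones under lower Ricci bounds}, preprint, arXiv:2612.27162.

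\bibitem{Sch} G.~Schwarz, Smooth functions invariant under the action of a compact Lie group, Topology 14 (1975).

\bibitem{SZ} S.~Sun, R.~Zhang, Collapsing geometry of hyperk\"ahler 4-manifolds and applications, Acta Math. 233 (2024).

\bibitem{Wi} E.~Witten, A new proof of the positive energy theorem, Comm. Math. Phys. 80 (1981).

\end{thebibliography}

\end{document}
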